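\documentclass[10pt]{amsart}
\usepackage{mathrsfs,amsmath,amsthm,amssymb}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Mod}{\mathbf{Mod}}
\DeclareMathOperator{\Comod}{\mathbf{Comod}}
\DeclareMathOperator{\Coh}{\mathbf{Coh}}
\DeclareMathOperator{\QCoh}{\mathbf{QCoh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ev}{ev}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

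\title[Recognizing stacks with affine stabilizers]{Tannakian recognition for Noetherian stacks with affine stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sch\"appi's recognition theorem describes categories of coherent sheaves in terms of fiber functors, provided that there are enough dualizable objects. This hypothesis forces the diagonal to be affine, and it already excludes some schemes of finite type over a field.

We prove a recognition theorem for all Noetherian fpqc stacks with affine stabilizers. Nothing is assumed about the diagonal, the characteristic, or the supply of vector bundles. Duals are replaced by internal homs and by a condition on $\Tor_1$ at each point. Higher stacks have to be allowed, and the resulting correspondence between stacks and tensor categories is a biequivalence.
\end{abstract}

\maketitle
\tableofcontents

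\section{Introduction}

Tannaka duality consists of two statements. The first recovers a geometric object from a tensor category attached to it, and the second says which tensor categories occur. For gerbes with affine band, both are due to Saavedra and Deligne \cite{Saa,Del}.

The first statement is now known in great generality. Lurie \cite{Lur} proved it for stacks with affine diagonal, under a tameness condition which Stefanich later removed \cite{Ste}. Hall and Rydh \cite{HR} proved it for morphisms from locally excellent stacks to Noetherian Artin stacks with affine stabilizers. They allow an arbitrary diagonal, and they show that the hypothesis on stabilizers is necessary. Derived versions can be found in \cite{BHL,MS}.

Less is known about the second statement. Sch\"appi \cite[Theorem~1.1.2]{Sch12} showed that an abelian tensor category has a fiber functor and enough dualizable objects if and only if it comes from a coherent fpqc stack with affine diagonal and the resolution property. He later removed the coherence assumption \cite{Sch14} and, in characteristic zero, replaced the fiber functor by intrinsic conditions \cite{Sch18}. These results all require the dualizable objects to generate. The recognition problem for general stacks is mentioned and left open in both \cite{Lur} and \cite{HR}.

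In this paper we solve it for Noetherian fpqc stacks with affine stabilizers.

\subsection{Pointwise Tannakian categories and the recognition theorem}

By a \emph{tensor category} we mean an essentially small abelian symmetric monoidal category whose tensor product is right exact in each variable. It is \emph{closed} if it has internal homs $[M,N]$. A \emph{tensor functor} is a right exact strong symmetric monoidal functor. All rings are commutative.

\begin{dfn}\label{dfn:main}
Let $\cA$ be a closed tensor category. A \emph{closed fiber functor} is a faithful and exact tensor functor $w\colon\cA\to\Mod_B$ with finitely presented values such that the canonical maps $w[M,N]\to\Hom_B(wM,wN)$ are bijective. We call $\cA$ \emph{pointwise Tannakian} if:
\begin{enumerate}
\item[i)] It has a closed fiber functor $w\colon\cA\to\Mod_B$ with $B$ Noetherian;
\item[ii)] For every $M\in\cA$ and every prime $\p$ of $B$, some morphism $M'\to M$ induces a surjection on $w(-)\otimes_B\kappa(\p)$ and the zero map on $\Tor_1^B(w(-),\kappa(\p))$.
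\end{enumerate}
\end{dfn}

Condition ii) does not depend on $w$ (Proposition~\ref{prop:local}). In Sch\"appi's weakly Tannakian categories, $M'\to M$ can be taken to be an epimorphism with $M'$ dualizable. Presentations by dualizable objects then provide internal homs, and every fiber functor preserves these. Thus a weakly Tannakian category with a fiber functor over a Noetherian ring is pointwise Tannakian.

On the geometric side we replace flat affine groupoids by hypergroupoids, following Pridham \cite{Pri}. A \emph{stack} is a hypersheaf of spaces on the fpqc site of affine schemes in a fixed universe, and a \emph{1-stack} is one with values in groupoids. If $U_\bullet$ is a simplicial object and $K$ is a finite simplicial set, we write $U^K$ for the object of maps $K\to U_\bullet$.

\begin{dfn}
A simplicial affine scheme $U_\bullet$ is a \emph{flat hypergroupoid} if the horn maps $U_m\to U^{\Lambda^m_k}$ are faithfully flat for all $m\geq1$ and $0\leq k\leq m$. It \emph{presents} the stack associated to it. A stack $X$ is \emph{Noetherian} if it has such a presentation with $U_0$ Noetherian, and $\Coh(X)$ is then the category of finitely presented quasi-coherent sheaves. We say that $X$ has \emph{affine stabilizers} if for every field $k$ and every $z\in X(k)$, the automorphism stack $\Omega_zX$ is an affine $k$-scheme.
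\end{dfn}

Every Noetherian scheme, algebraic space or Artin stack has such a presentation \cite[\S4]{Pri}. Passing to the associated fpqc stack changes neither its coherent sheaves nor its stabilizers. As in \cite{Nau,Sch12}, we reserve the term \emph{algebraic stack} for the 1-stack associated to a flat Hopf algebroid. Such a stack has affine diagonal.

\begin{thm}\label{thm:recognition}
A tensor category $\cA$ is pointwise Tannakian if and only if there is a Noetherian stack $X$ with affine stabilizers and a symmetric monoidal equivalence
\[
\cA\simeq\Coh(X).
\]
Given any closed fiber functor $w$ over a Noetherian ring $B$, the stack $X$ has a presentation with $U_0=\Spec B$ under which $w$ becomes restriction to $U_0$.
\end{thm}

An $R$-linear structure on $\cA$ is a homomorphism from $R$ to the endomorphism ring of the unit $\one$, that is, a morphism $X\to\Spec R$. The theorem therefore holds over any base ring.

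In \S\ref{section:examples} we show that neither condition ii) nor the closedness of $w$ can be omitted, and that 1-stacks do not suffice. As in \cite{Sch12}, the fiber functor is part of the hypothesis. We give no intrinsic criterion for its existence, and no criterion for $X$ to be an Artin stack. For non-Noetherian $B$ we only treat the case of affine diagonal (Proposition~\ref{prop:nuclear}).

\subsection{The embedding theorem}

The stack in Theorem~\ref{thm:recognition} is unique. This follows from the next result, the analogue of \cite[Theorem~1.1]{HR} for our class of stacks.

\begin{thm}\label{thm:embedding}
Let $X'$ and $X$ be Noetherian stacks, and suppose that $X$ has affine stabilizers. Then $f\mapsto f^*$ is an equivalence from $\Map(X',X)$ to the groupoid of tensor functors $\Coh(X)\to\Coh(X')$.

Consequently $\Coh$ is a contravariant biequivalence between Noetherian stacks with affine stabilizers and the 2-category of pointwise Tannakian categories, tensor functors and monoidal natural isomorphisms.
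\end{thm}

In particular $X(S)$ is an ordinary groupoid whenever $S$ is Noetherian.

\subsection{The proof strategy}

Let $F=\Fib(\cA)$ be the 1-stack whose $S$-points are all tensor functors $\cA\to\Mod_S$ with finitely presented values. In \S\S\ref{section:nuclear} and \ref{section:primes} we show that the infinitesimal neighborhoods $F_{P,n}$ of the points of $F$ are algebraic stacks. The use of tensor localizations and infinitesimal neighborhoods goes back to \cite{BC,HR}, where the stack is given in advance. In \S\ref{section:stacks} we study the corresponding neighborhoods in a Noetherian stack and deduce that our conditions are necessary.

The main difficulty is to assemble a stack from the $F_{P,n}$. The groupoid of isomorphisms of $w$ is in general not representable, and we have no finite stratification to induct on. In \S\ref{section:covers} we construct flat affine covers of such functors by a transfinite inverse limit which corrects one fiber at a time. The underlying modules are products of completed free modules, as in Enochs' description of flat cotorsion modules \cite{Eno}. In \S\ref{section:proofs} we apply this in every simplicial degree to obtain $X$. The same construction gives the embedding theorem.

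Throughout, a \emph{flat cover} is a morphism of presheaves or stacks which is representable by faithfully flat affine morphisms. Fiber products of stacks are homotopy fiber products, and an epimorphism of stacks is a locally surjective morphism.

\section{Nuclear morphisms and algebraic stacks}\label{section:nuclear}

In this section $w\colon\cA\to\Mod_B$ is a closed fiber functor over an arbitrary ring. Its extension to $\Ind(\cA)$, again written $w$, is a faithful and exact left adjoint, hence comonadic. Since the modules $wM$ are finitely presented, the right adjoint $w_*$ preserves filtered colimits, and $w[M,N]\cong\Hom_B(wM,wN)$ for all $M\in\cA$ and $N\in\Ind(\cA)$.

\subsection{Nuclear morphisms}

Write $M^\vee=[M,\one]$. We use a local form of the categorical notion of nuclear morphism \cite{HiRo}.

\begin{dfn}
A morphism $u\colon M'\to M$ of $\cA$ is \emph{nuclear} if its name $\one\to[M',M]$ factors through the image of $M\otimes M'^\vee$. Equivalently, there are an epimorphism $e\colon Z\to\one$ and a morphism $z\colon Z\to M\otimes M'^\vee$ with
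\begin{equation}\label{eq:nuclear}
(M\otimes\ev)\circ(z\otimes M')=e\otimes u.
\end{equation}
\end{dfn}

\begin{lemma}\label{lemma:nuclear}
If $u$ is nuclear and $f\colon\cA\to\Mod_S$ is a tensor functor, then $f(u)$ factors through a finite free module. Conversely, if $w(u)$ factors through a finite free module, then $u$ is nuclear.
\end{lemma}

\begin{proof}
Applying $f(z)$ to a preimage of $1$ under $f(e)$ gives an element $\sum m_i\otimes\varphi_i$ with $f(u)=\sum\langle\varphi_i,-\rangle m_i$. For the converse, $w$ sends the cokernel of $M\otimes M'^\vee\to[M',M]$ to the module of maps $wM'\to wM$ modulo those which factor through a finite free module. Now use that $w$ is faithful.
\end{proof}

\subsection{Recognizing Hopf algebroids}

\begin{prop}\label{prop:nuclear}
The following are equivalent:
\begin{enumerate}
\item[a)] Every object of $\cA$ is the target of a nuclear epimorphism;
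\item[b)] The functor $w_*$ is exact;
\item[c)] There is a flat Hopf algebroid $(B,\Gamma)$ and a symmetric monoidal equivalence $\Ind(\cA)\simeq\Comod(B,\Gamma)$ over $\Mod_B$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly c) implies b). Assume b), let $M\in\cA$, and choose a surjection $B^r\to wM$. Pulling back $w_*B^r\to w_*wM$ along the unit gives an epimorphism $M''\to M$ whose image under $w$ factors through $B^r$. Some $M'\to M''$ with $M'\in\cA$ still maps onto $M$. This proves a).

Assume a), and let $N'\to N$ be a surjection of $B$-modules. Any map $wM\to N$ with $M\in\cA$ lifts to $N'$ after composition with a nuclear epimorphism. Hence $w_*N'\to w_*N$ is an epimorphism, and b) holds.

It remains to deduce c). Fix a $B$-module $N$ and put $G(M)=w_*(wM\otimes N)$. This functor is right exact, and there are associative and unital natural maps $\chi_{L,M}\colon L\otimes G(M)\to G(L\otimes M)$. We claim that $\chi_M=\chi_{M,\one}$ is invertible. Choose a nuclear epimorphism $u\colon M'\to M$, with $e$ and $z$ as in \eqref{eq:nuclear}. Let $\psi$ be the composite
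\[
Z\otimes G(M')\xrightarrow{z}M\otimes M'^\vee\otimes G(M')\xrightarrow{\chi}M\otimes G(M'^\vee\otimes M')\xrightarrow{\ev}M\otimes G(\one).
\]
Naturality, associativity and \eqref{eq:nuclear} give
\[
\chi_M\circ\psi=e\otimes G(u),\qquad\psi\circ(Z\otimes\chi_{M'})=e\otimes u\otimes G(\one).
\]
The first equation shows that $\chi_M$ is an epimorphism for every $M$. In particular $\chi_{\ker u}$ is an epimorphism, so a diagram chase shows that $\ker\chi_{M'}\to\ker\chi_M$ is an epimorphism. By the second equation this map is zero. This proves the claim for $M\in\cA$, and it extends to ind-objects by taking filtered colimits.

Thus $w\dashv w_*$ satisfies the projection formula, and the comonad $ww_*$ is Hopf monoidal by \cite[Proposition~4.4]{CLS}. It is also exact and cocontinuous. Such a symmetric monoidal comonad on $\Mod_B$ is given by a flat Hopf algebroid (see the proof of \cite[Corollary~2.3.2]{Sch12}).
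\end{proof}

The equivalence in the next proposition also follows from \cite[Theorem~1.0.3]{Ste}. Closedness allows a short proof.

\begin{prop}\label{prop:points}
In the situation of Proposition~\ref{prop:nuclear}, let $Z$ be the algebraic stack associated to $(B,\Gamma)$.
\begin{enumerate}
\item[a)] The morphism $Z\to\Fib(\cA)$ is an equivalence, and every monoidal natural transformation between $S$-points of $\Fib(\cA)$ is invertible.
\item[b)] If $f\in\Fib(\cA)(S)$ is faithful and exact, then $\Spec S\to Z$ is a flat cover.
\end{enumerate}
\end{prop}

\begin{proof}
We extend each $f\in\Fib(\cA)(S)$ to ind-objects. By \cite[Theorem~1.2.1 and Corollary~4.3.6]{Sch12}, the groupoid $Z(S)$ is equivalent to the category of cocontinuous tensor functors which send the algebra $\Gamma=w_*B$ to a faithfully flat $S$-algebra, with all monoidal natural transformations between them. So for a) we must show that $f(\Gamma)$ is faithfully flat.

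Write $\one\to\Gamma$ as a filtered colimit of morphisms $\one\to\Gamma_i$ of $\cA$. As $w\Gamma$ is flat, for each $i$ some transition map $w\Gamma_i\to w\Gamma_j$ factors through a finite free module. By Lemma~\ref{lemma:nuclear} the same holds for $f$, so $f(\Gamma)$ is flat. The counit $w\Gamma\to B$ splits $B\to w\Gamma_i$. Since $w$ is closed, $\Gamma_i^\vee\to\one$ is an epimorphism, and therefore $S\to f\Gamma_i$ is split injective. Hence $S\to f(\Gamma)$ is pure, and so faithfully flat.

For b), the fiber product $\Spec S\times_Z\Spec B$ is $\Spec f(\Gamma)$, and $f(\Gamma)\otimes_B-\cong fw_*$ is faithful and exact. The claim follows by descent.
\end{proof}

\section{The primes of a closed tensor category}\label{section:primes}

From now on $w\colon\cA\to\Mod_B$ is a closed fiber functor over a Noetherian ring, so all objects of $\cA$ are Noetherian. We put $F=\Fib(\cA)$ and regard $w$ as a morphism $U=\Spec B\to F$.

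\subsection{Infinitesimal neighborhoods}

An \emph{ideal} is a subobject of $\one$, and $IM$ is the image of $I\otimes M\to M$. An ideal $P\neq\one$ is \emph{prime} if $IJ\subseteq P$ implies $I\subseteq P$ or $J\subseteq P$. For $f\in F(S)$ we write $IS$ for the image of $fI\to S$. If $\p$ is a prime of $S$, the largest ideal $P$ with $PS\subseteq\p$ is prime, and we say that $\p$ \emph{lies over} $P$.

\begin{lemma}\label{lemma:primes}
Let $P$ be a prime of $\cA$. Every prime of $B$ which is minimal over $PB$ lies over $P$. If $\p\subseteq B$ lies over $P$, then $(wM)_\p=0$ if and only if $IM=0$ for some $I\not\subseteq P$.
\end{lemma}

\begin{proof}
Suppose that $IB$ is contained in a minimal prime of $PB$. Then $\Hom_B(B/IB,B/PB)\neq0$, so the subobject $J/P=[\one/I,\one/P]$ of $\one/P$ is nonzero. From $IJ\subseteq P$ we get $I\subseteq P$. The second claim holds because $w$ sends the kernel of $\one\to[M,M]$ to the annihilator of $wM$.
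\end{proof}

Let $P$ be prime and $n\geq1$. We write $\cA_{P,n}$ for the Serre quotient of the category of objects killed by $P^n$ by those which are also killed by some $I\not\subseteq P$. Let $F_{P,n}\subseteq F$ be the full substack of those $f\in F(S)$ with
\[
P^nS=0\quad\text{and}\quad IS=S\text{ for all }I\not\subseteq P.
\]
For any $Y$ over $F$ we put $Y|_{P,n}=Y\times_FF_{P,n}$. If $\p\subseteq B$ lies over $P$, we put $B_{\p,n}=B_\p/P^nB_\p$. We denote the morphism $\Spec B_{\p,n}\to F_{P,n}$, and also its source, by $x_\p$.

\begin{lemma}
The category $\cA_{P,n}$ is a closed tensor category with $\Fib(\cA_{P,n})\simeq F_{P,n}$, and each $x_\p^*\colon\cA_{P,n}\to\Mod_{B_{\p,n}}$ is a closed fiber functor.
\end{lemma}

\begin{proof}
The objects killed by $P^n$ form a closed tensor category with unit $\one/P^n$. By Lemma~\ref{lemma:primes}, the morphisms inverted in the quotient are those inverted by $w(-)_\p$. They are therefore stable under tensor products and internal homs. These two functors and their adjunction descend to the quotient, and the claim about $x_\p^*$ follows.

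Let $f\in F_{P,n}(S)$. Then $fM=f(M/P^nM)$, and $f$ kills every object killed by some $I\not\subseteq P$. It also inverts every inclusion $M'\subseteq M$ with $IM\subseteq M'$: the map $I\otimes M\to M'$ and a preimage of $1$ in $fI$ give an inverse. So $f$ factors through $\cA_{P,n}$. The converse is clear.
\end{proof}

\subsection{Algebraicity of the neighborhoods}

\begin{prop}\label{prop:local}
Condition \textup{ii)} of Definition~\ref{dfn:main} holds if and only if every object of every $\cA_{P,n}$ is the target of a nuclear epimorphism. In this case $F_{P,n}$ is an algebraic stack and $\QCoh(F_{P,n})\simeq\Ind(\cA_{P,n})$.
\end{prop}

\begin{proof}
Let $\p$ lie over $P$, and put $k=\kappa(\p)$. If $L$ is a finite $B_\p$-module and $G\to L$ is a minimal free cover with kernel $K$, then $\Tor_1(L,k)=K/\p K$. The natural map
\begin{equation}\label{eq:tor}
\Tor_1^{B_\p}(L,k)\to\Tor_1^{B_{\p,n}}(L/P^nL,k)
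\end{equation}
is the quotient by the image of $K\cap P^nG$. It is thus surjective, and by the Artin--Rees lemma it is bijective for large $n$.

Assume ii), and take $\p$ minimal over $PB$, so that $\p^\ell B_{\p,n}=0$ for some $\ell$. If $P^nM=0$ and $M'\to M$ is as in ii), then $M'/P^nM'\to M$ is an epimorphism in $\cA_{P,n}$. It induces zero on $\Tor_1^{B_{\p,n}}(-,k)$. A lift to minimal free covers over $B_{\p,n}$ therefore sends the first kernel into $\p$ times the second. A composite of $\ell$ such morphisms kills the kernel, so it factors through a free module and is nuclear.

Conversely, fix $M$ and $\p$, and choose $n$ such that \eqref{eq:tor} is bijective for $L=(wM)_\p$. Represent a nuclear epimorphism of $\cA_{P,n}$ by a morphism $M_0\to M/P^nM$ of $\cA$, and let $M'\to M$ be its pullback to $M$. This morphism is surjective at $\p$, and over $B_{\p,n}$ it factors through a free module. So it satisfies ii).

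The last assertion follows from Propositions~\ref{prop:nuclear} and \ref{prop:points}.
\end{proof}

The functor $U|_{P,n}$ is an intersection of possibly infinitely many open subschemes of $\Spec B/P^nB$. We cover it using Jouanolou's device \cite{Jou}. For each $I\not\subseteq P$ choose generators $b_1,\dots,b_r$ of $IB$, and let $J_P$ be the tensor product, over all such $I$, of the flat $B$-algebras $B[y_1,\dots,y_r]/(1-\sum b_iy_i)$.

\begin{lemma}\label{lemma:jouanolou}
A $B$-algebra $T$ receives a map from $J_P$ if and only if $IT=T$ for all $I\not\subseteq P$. If $\cA$ is pointwise Tannakian, then $(\Spec J_P)|_{P,n}=\Spec J_P/P^nJ_P$ is a flat cover of both $U|_{P,n}$ and $F_{P,n}$.
\end{lemma}

\begin{proof}
The first claim is clear. For such $T$, the flat $T$-algebra $J_P\otimes_BT$ has a retraction, so it is faithfully flat. The functor $\cA_{P,n}\to\Mod_{J_P/P^nJ_P}$ is exact. It is faithful because $J_P$ maps to $B_\p$ for $\p$ over $P$. Now apply Proposition~\ref{prop:points}.
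\end{proof}

\section{Noetherian stacks with affine stabilizers}\label{section:stacks}

In this section we prove that the conditions of Theorem~\ref{thm:recognition} are necessary. We also establish a comparison lemma which is needed in both directions.

\subsection{Generalities on hypergroupoids}\label{section:hypergroupoids}

We use two facts about locally Kan simplicial presheaves (see \cite{Jar} and \cite[\S1]{Pri}). Pullbacks along local Kan fibrations are homotopy pullbacks. A morphism has locally surjective matching maps if and only if it is a local Kan fibration which induces an equivalence of stacks.

Let $U_\bullet$ be a flat hypergroupoid presenting $X$, and put $U=U_0$. A horn can be built from any of its vertices by filling horns of smaller dimension. So $U^{\Lambda^m_k}$ and $U_m$ are flat over $U$ via each vertex. The d\'ecalage $U_{\bullet+1}$ is homotopy equivalent to $U$, and the last face map $U_{\bullet+1}\to U_\bullet$ is a local Kan fibration. Hence
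\[
R_m=U_{m+1}\times_{U_m}U
\]
defines a simplicial affine scheme over $U\times U$ which presents $U\times_XU$, and $R_0=U_1$. Its horn maps are base changes of horn maps of $U_\bullet$. Thus $R_\bullet$ is a flat hypergroupoid, as is its base change to any affine scheme over $U\times U$.

Now let $U_\bullet$ be any simplicial affine scheme, possibly truncated, with an augmentation to a 1-stack $F$. This amounts to a simplicial map to the \v{C}ech nerve $W_\bullet$ of $U\to F$ which is the identity in degree zero. The \emph{matching objects} are
\[
Y_0=F,\qquad Y_m=U^{\partial\Delta^m}\times_{W^{\partial\Delta^m}}W_m\quad(m\geq1).
\]
Explicitly, $Y_1=U\times_FU$, the subfunctor $Y_2\subseteq U^{\partial\Delta^2}$ consists of the triangles which commute in $F$, and $Y_m=U^{\partial\Delta^m}$ for $m\geq3$. Since $W_\bullet$ is the nerve of a groupoid, adding the missing face to a horn gives
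\begin{equation}\label{eq:horn}
Y_m=U^{\Lambda^m_k}\times_{Y_{m-1}}U_{m-1}\qquad(m\geq1).
\end{equation}

We will twice use the following remark. If $\Spec S''\to\Spec S'$ is an epimorphism of sheaves, then $S'\to S''$ is pure. So if these are algebras over a ring $S$ and $S''$ is flat over $S$, then so is $S'$.

\begin{lemma}\label{lemma:matching}
Let $U_\bullet$ be a flat hypergroupoid presenting $X$, and let $X\to F$ be a morphism to a 1-stack. Let $Z\subseteq F$ be a full substack with affine diagonal over which $X\to F$ is an equivalence. Then $U_m\to Y_m$ is a flat cover over $Z$ for all $m\geq1$. If $Z=F$, the same holds for $m=0$.
\end{lemma}

\begin{proof}
Restrict everything to $Z$. The morphisms in question are affine because $Z$ has affine diagonal. Since $U_1\to U\times_XU=W_1$ is an epimorphism, $U_\bullet\to W_\bullet$ is a local Kan fibration. It induces an equivalence of stacks, so all $U_m\to Y_m$ are epimorphisms.

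The composite $U_{m+1}\to Y_{m+1}\to U^{\Lambda^{m+1}_0}$ is flat, so the second morphism is flat by the above remark. By \eqref{eq:horn} it is the base change of $U_m\to Y_m$ along $U^{\Lambda^{m+1}_0}\to Y_m$. The latter is an epimorphism, because the epimorphism $U_{m+1}\xrightarrow{d_0}U_m\to Y_m$ factors through it. Flatness of $U_m\to Y_m$ follows by descent.
\end{proof}

\subsection{Artinian points}

\begin{prop}\label{prop:artinian}
Let $X$ be a stack with affine stabilizers which is presented by a flat hypergroupoid $U_\bullet$. If $x=\Spec A\to U$ is a morphism with $A$ Artinian local, then $x\times_Xx$ is an affine scheme.
\end{prop}

\begin{proof}
First let $A=k$ be a field. Let $E\subseteq\Spec(k\otimes k)$ be the image sheaf of $R=x\times_Xx$. It is an equivalence relation on $\Spec k$, and $R\to E$ is a torsor under the affine group scheme $\Omega_xX$. So $R$ is a sheaf of sets with affine diagonal, and it suffices to show that $E$ is affine. Put $V=x\times_UU_1\times_Ux$. Lemma~\ref{lemma:matching}, applied to the presentation of $R$, shows that $V\to R$ is a flat cover. Hence so is $V\to E$.

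Let $\bar E=\Spec\Sigma\supseteq E$, where $\Sigma$ is the image of $k\otimes k\to\cO(V)$. Since $\Sigma\otimes_k\Sigma\to\cO(V)\otimes_k\cO(V)$ is injective, $\bar E$ is again an equivalence relation. By Sweedler's theorem \cite[Theorem~2.1]{Swe}, every quotient coring of $k\otimes k$ has the form $k\otimes_{k_0}k$ for a subfield $k_0$. So $\Sigma$ is the filtered union, along flat maps, of the Noetherian Gorenstein rings $k\otimes_{k_0}k'$ with $k'/k_0$ finitely generated.

Let $\eta$ be a minimal prime of $\Sigma$. Then $\Sigma_\eta$ is a filtered union of self-injective Artinian rings, so the injection $\Sigma_\eta\to\cO(V)_\eta$ is pure. Moreover $V\times_{\bar E}V=V\times_EV$ is flat over $V$. Flatness descends along pure ring maps \cite[Tag~08XD]{Stacks}. It follows that the nonempty scheme $V_\eta$ is flat over $\bar E$.

Composition in $\bar E$ gives a morphism
\[
\mu\colon V_\eta\times_kV\to\bar E,\qquad(a,v)\mapsto av,
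\]
which factors through $E$. It is flat, being the composite of the flat map $V_\eta\times_kV\to\bar E\times_kV$, the shearing isomorphism $(g,v)\mapsto(gv,v)$, and a projection. For $g\in\bar E(K)$ with $K$ a field, the morphism $V_\eta\times_k\Spec K\to\bar E$, $a\mapsto a^{-1}g$, is flat for the same reason. Its fiber product with $V$ is nonempty because $\Sigma\to\cO(V)$ is injective. Thus $\mu$ is surjective, and $E=\bar E$.

Now let $A$ be arbitrary, with residue field $k$. Let $R'_\bullet$ be the flat hypergroupoid presenting $R'=x\times_Xx$. The kernel $\mathfrak n$ of $A\otimes A\to k\otimes k$ is nilpotent, and it cuts out the affine scheme $R$ in $R'$. For $M\in\QCoh(R')$, the cosimplicial module $M(R'_\bullet)$ has no higher cohomology, and $H^0(R',M)\neq0$ if $M\neq0$. Indeed, both claims reduce to the case $\mathfrak nM=0$, where they follow from flat descent on $R$.

So $\cO$ is a finitely presented projective generator of $\QCoh(R')$. With $\Sigma'=H^0(R',\cO)$, pullback $\Mod_{\Sigma'}\to\QCoh(R')$ is therefore an equivalence. In particular each $R'_m$ is flat over $\Sigma'$, and $\Spec\Sigma'/\mathfrak n\Sigma'=R$. By Lemma~\ref{lemma:matching}, the matching maps of $R'_\bullet\to\Spec\Sigma'$ are faithfully flat modulo $\mathfrak n$. By the fiberwise criterion for nilpotent ideals \cite[Tag~06A5]{Stacks} they are faithfully flat. Hence $R'\simeq\Spec\Sigma'$.
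\end{proof}

\subsection{Comparing comonads}

Let $X$ be a Noetherian stack, presented by $U_\bullet$ with $U=\Spec B$ Noetherian. Write $p\colon U\to X$ for the projection, $\Gamma^m=\cO(U_m)$, and $s,t\colon B\to\Gamma^1$ for the maps given by the vertices $0$ and $1$. As all vertex maps are flat, $\QCoh(X)$ is abelian, $\Coh(X)$ is a closed tensor category, and $p^*$ is a closed fiber functor on it.

\begin{lemma}\label{lemma:pushforward}
The functor $p^*$ has a right adjoint $p_*$ with
\[
p^*p_*N=H^0(U\times_XU,\mathrm{pr}_2^*N)\subseteq\Gamma^1\otimes_tN.
\]
Moreover $\QCoh(X)\simeq\Ind(\Coh(X))$.
\end{lemma}

\begin{proof}
The displayed module is the equalizer of $\cO(R_0)\otimes_tN\rightrightarrows\cO(R_1)\otimes_tN$. Its formation commutes with flat base change in the first factor and with filtered colimits in $N$. So the modules $H^0(U_m\times_XU,\mathrm{pr}_2^*N)$ form a quasi-coherent sheaf $p_*N$. The adjunction holds because $U$ is the colimit of $U_\bullet\times_XU$.

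For the last claim we follow Serre \cite[\S1]{Ser}. Let $M\in\QCoh(X)$ and $m\in p^*M$. The image of $m$ under the unit comes from $p^*p_*L$ for a finitely generated $L\subseteq p^*M$. The kernel $M'$ of $M\to p_*(p^*M/L)$ satisfies $m\in p^*M'\subseteq L$. Thus $M$ is the union of its coherent subsheaves, and these are Noetherian objects.
\end{proof}

\begin{lemma}\label{lemma:comparison}
Let $w\colon\cA\to\Mod_B$ be a closed fiber functor, and let $\Phi\colon\cA\to\Coh(X)$ be a tensor functor with $p^*\Phi=w$. Write $x_{\p*}$ for the right adjoint of $x_\p^*$ on $\Ind(\cA_{P,n})$. Then $\Phi$ is an equivalence if and only if the base change map
\begin{equation}\label{eq:basechange}
x_\q^*x_{\p*}N\to H^0(x_\q\times_Xx_\p,\mathrm{pr}_2^*N)
\end{equation}
is bijective for all $P$ and $n$, all primes $\p,\q$ of $B$ over $P$, and all $B_{\p,n}$-modules $N$.
\end{lemma}

\begin{proof}
Both $\Ind(\cA)$ and $\QCoh(X)$ are comonadic over $\Mod_B$. So $\Phi$ is an equivalence if and only if the base change map $\theta\colon ww_*\to p^*p_*$ is invertible. Both functors are left exact and preserve filtered colimits. Every injective $B$-module is a sum of injective hulls of residue fields, and each hull is a union of modules over rings $B_{\p,n}$. It is therefore enough to test $\theta$ on $B_{\p,n}$-modules $N$.

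The functor $j^*\colon\Ind(\cA)\to\Ind(\cA_{P,n})$ is reduction modulo $P^n$ followed by a Gabriel localization \cite{Gab}. Its right adjoint $j_*$ is thus fully faithful. From $w_*N=j_*x_{\p*}N$ we see that $ww_*N$ is killed by $P^n$, and that its localization at $\q$ is $x_\q^*j^*j_*x_{\p*}N=x_\q^*x_{\p*}N$.

An ideal of $\cA$ generates the same ideal of $\Gamma^1$ via $s$ and via $t$. So $p^*p_*N\subseteq\Gamma^1\otimes_tN$ is killed by $P^n$, and it has no $I$-torsion for $I\not\subseteq P$. By the equalizer formula, its localization at $\q$ is the target of \eqref{eq:basechange}. Thus \eqref{eq:basechange} is $(\theta_N)_\q$, which proves necessity.

Suppose that $(\theta_N)_\q$ is bijective for all $\q$ over $P$. Consider an element of $\ker\theta_N$ or $\coker\theta_N$. The finitely many minimal primes of its annihilator lie over primes strictly containing $P$, so it is killed by some $I\not\subseteq P$. For such an ideal we have $[I,w_*N]\cong w_*\Hom_B(IB,N)=w_*N$. Since $w$ is closed, it follows that
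\[
ww_*N\to\Hom_B(IB,ww_*N)
\]
is bijective. Injectivity of this map shows that $\ker\theta_N=0$. If $z\in p^*p_*N$ satisfies $Iz\subseteq ww_*N$, then surjectivity gives $z_0\in ww_*N$ with $I(z-z_0)=0$. Hence $z=z_0$, and $\theta_N$ is bijective.
\end{proof}

\subsection{Necessity of the conditions}

\begin{prop}\label{prop:necessity}
Let $X$ be a Noetherian stack with affine stabilizers. Then $\cA=\Coh(X)$ is pointwise Tannakian, and the tautological morphism $X\to F=\Fib(\cA)$ is an equivalence over each $F_{P,n}$.
\end{prop}

\begin{proof}
Choose $\q$ minimal over $PB$, and put $A=B_{\q,n}$ and $x=x_\q$. We first show that $x\to X|_{P,n}$ is an epimorphism. If $\p$ lies over $P$, the kernel of $\one\to p_*\kappa(\p)$ is $P$ by adjunction. So $s\colon B/PB\to\Gamma^1\otimes_t\kappa(\p)$ is injective, and the minimal prime $\q$ is in the image of the map on spectra. Hence the image of
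\[
t\colon\Spec(A\otimes_s\Gamma^1)\to\Spec B/P^nB
\]
contains every prime over $P$. This morphism is flat, since $A\otimes_s\Gamma^1$ is a localization of $\Gamma^1/P^n\Gamma^1$. It is therefore a flat cover of $U|_{P,n}$. So every point of $U|_{P,n}$ is locally isomorphic in $X$ to a point of $x$, as claimed.

By Proposition~\ref{prop:artinian}, $x\times_Xx$ is an affine scheme $\Spec\Sigma$. It receives an epimorphism from $x\times_UU_1\times_Ux$, which is flat over $A$ on either side. So $(A,\Sigma)$ is a flat Hopf algebroid, and its associated stack is $X|_{P,n}$. Lemma~\ref{lemma:comparison}, applied to the identity functor, shows that $\Ind(\cA_{P,n})\to\Comod(A,\Sigma)$ induces an isomorphism of comonads on $\Mod_A$. It is thus an equivalence. Both assertions now follow from Propositions~\ref{prop:nuclear}, \ref{prop:points} and \ref{prop:local}.
\end{proof}

\section{Constructing flat covers}\label{section:covers}

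In this section $\cA$ is pointwise Tannakian, with $U\to F$ as in \S\ref{section:primes}. A morphism over $F$ is a \emph{formal cover} if it is a flat cover over each $F_{P,n}$. Formal covers are stable under composition and base change.

We fix a Noetherian ring $A$ and a point $f\in F(A)$. We write $f_T$ for its base change to an $A$-algebra $T$. Unlabeled tensor products are over $A$.

\subsection{Recollections about flatness}

\begin{lemma}\label{lemma:fiberwise}
Let $S$ be an $A$-algebra.
\begin{enumerate}
\item[a)] An $S$-module $E$ is flat if $\Tor_i^S(N,E)=0$ for all $i>0$, all primes $\p$ of $A$, and all $S\otimes\kappa(\p)$-modules $N$.
\item[b)] A homomorphism $S\to S'$ of flat $A$-algebras is faithfully flat if all the maps $S\otimes\kappa(\p)\to S'\otimes\kappa(\p)$ are.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $N$ good if $\Tor_i^S(N,E)=0$ for all $i>0$. If a) fails, let $\mathfrak a\subseteq A$ be maximal among the ideals killing a module $N$ which is not good. Good modules are closed under extensions, so $\mathfrak a$ is prime. The kernel and cokernel of $N\to N_{\mathfrak a}$ are filtered unions of modules killed by larger ideals, hence good. The module $N_{\mathfrak a}$ is good by assumption. So $N$ is good, a contradiction.

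In b), flatness over $A$ gives $\Tor_i^S(N,S')=\Tor_i^{S\otimes\kappa(\p)}(N,S'\otimes\kappa(\p))$, and a) applies.
\end{proof}

\begin{lemma}[{\cite[Tag~0912]{Stacks}}]\label{lemma:towers}
Let $\mathfrak a$ be an ideal of a Noetherian ring $A$. Let $(N_n)$ be a tower of surjections in which $N_n$ is a flat $A/\mathfrak a^n$-module. Then $N=\varprojlim N_n$ is flat over $A$, and $L\otimes N=\varprojlim L\otimes N_n$ for all finitely generated $L$.
\end{lemma}

\subsection{Admissible functors and their limits}

\begin{dfn}
Let $S$ be a flat $A$-algebra. A presheaf of sets $Y$ over $\Spec S$ is \emph{admissible} if it has one of the following forms:
\begin{enumerate}
\item[a)] $Y=\Spec S\times_FU$;
\item[b)] $Y$ is a formal cover of $\Spec S$, and there are an $S$-algebra $E$ and an automorphism $\gamma$ of $f_E$ such that $Y\subseteq\Spec E$ is the subfunctor on which $\gamma$ is the identity.
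\end{enumerate}
For an $A$-algebra $T$ we write $Y(T)$ for the set of $T$-points over $A$.
\end{dfn}

The goal of this section is the following result.

\begin{prop}\label{prop:flattening}
Let $Y$ be admissible, let $D^0$ be a flat $A$-algebra, and let $y^0\in Y(D^0)$. Then there are a homomorphism $D\to D^0$ of $A$-algebras and a lift $y\in Y(D)$ of $y^0$ such that $D$ is faithfully flat over $S$ and $y\colon\Spec D\to Y$ is a formal cover.
\end{prop}

The ring $D$ will be an iterated limit, so we need to know that $Y$ preserves certain limits. The delicate point is that a limit of isomorphisms of tensor functors is at first only a natural transformation.

\begin{lemma}\label{lemma:invertible}
Let $T$ be a flat $A$-algebra and $g\in F(T)$. A monoidal natural transformation $\alpha\colon g\to f_T$ with surjective components is invertible.
\end{lemma}

\begin{proof}
The kernel $K$ of $\alpha_M$ is finitely generated over $T$. By Nakayama's lemma it suffices to show that $K\otimes\kappa(\p)=0$ for each prime $\p$ of $A$. Let $\p$ lie over $P$, and put $A_n=A_\p/\p^nA_\p$.

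Surjectivity of $\alpha$ implies that each ideal of $\cA$ generates the same ideal of $T$ via $g$ and via $f$. So over $T\otimes A_n$ both functors lie in $F_{P,n}$, and $\alpha\otimes A_n$ is invertible by Proposition~\ref{prop:points}. Hence the connecting map
\[
\Tor_1^A(fM,A_n)\otimes T=\Tor_1^A(f_TM,A_n)\to K\otimes A_n
\]
is surjective. By the Artin--Rees lemma, $\Tor_1^A(fM,A_n)\to\Tor_1^A(fM,A_1)$ vanishes for large $n$. So the surjection $K\otimes A_n\to K\otimes A_1$ is zero.
\end{proof}

\begin{lemma}\label{lemma:limits}
Let $(T_i)$ be a diagram of $A$-algebras which is either a cospan with one surjective leg or a well-ordered tower of surjections. Suppose that its limit $T$ is flat over $A$ and is preserved by $L\otimes-$ for all finitely generated $L$. In the case of a tower, suppose also that $L\otimes T_\mu=\varprojlim_{\xi<\mu}L\otimes T_\xi$ at all limit stages $\mu$. Then $Y(T)=\varprojlim Y(T_i)$ for every admissible $Y$.
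\end{lemma}

\begin{proof}
In case b), this follows from $fM\otimes T=\varprojlim fM\otimes T_i$.

In case a), a compatible family of points gives homomorphisms from $S$ and $B$ to $T$, together with $B$-linear maps $wM\to fM\otimes T$. These form a unique monoidal natural transformation $\alpha\colon w_T\to f_T$ which induces the given isomorphisms over the $T_i$. By Lemma~\ref{lemma:invertible} it remains to show that $\alpha_M$ is surjective.

Generators of $wM$ give compatible surjections $\varphi_i\colon T_i^r\to fM\otimes T_i$. Let $(m_i)$ be an element of $fM\otimes T$. If $T_j\to T_i$ is surjective with kernel $\mathfrak k$, then $\varphi_j$ maps $\mathfrak k^{\oplus r}$ onto the kernel of $fM\otimes T_j\to fM\otimes T_i$. So every preimage of $m_i$ lifts to a preimage of $m_j$.

For a cospan, choose a preimage at the source of the arbitrary leg, map it to the middle, and lift it along the surjective leg. For a tower, lift recursively and pass to the limit at limit stages. In both cases we get a preimage of $(m_i)$ in $T^r$.
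\end{proof}

\subsection{Correcting one fiber at a time}

For a prime $P$ of $\cA$, put $Y^P=\Spec S\times_F\Spec J_P$ in case a), and $Y^P=Y$ in case b). Lemma~\ref{lemma:jouanolou} gives two properties:
\begin{enumerate}
\item[(1)] Over each $F_{P,n}$, the functor $Y^P$ is a flat cover of both $Y$ and $\Spec S$;
\item[(2)] If $\p\subseteq A$ lies over $P$, every point of $Y$ with values in an $A_\p$-algebra lifts to $Y^P$.
\end{enumerate}

\begin{lemma}\label{lemma:step}
Let $D$ be a flat $A$-algebra, $y\in Y(D)$, and $\p$ a prime of $A$. There are a homomorphism $D'\to D$ of $A$-algebras and a lift $y'\in Y(D')$ of $y$ with the following properties. As a map of $A$-modules, $D'\to D$ is split surjective, and its kernel is a flat $A_\p$-module. The scheme $\Spec(D'\otimes\kappa(\p))$ is a flat cover of both $Y\otimes\kappa(\p)$ and $\Spec(S\otimes\kappa(\p))$.
\end{lemma}

\begin{proof}
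Let $\p$ lie over $P$. Put $A_n=A_\p/\p^nA_\p$, $D_n=D\otimes A_n$ and $\hat D=\varprojlim D_n$. By (1), $Y^P\otimes A_n=\Spec C_n$ for a faithfully flat $S\otimes A_n$-algebra $C_n$. By (2), the image of $y$ in $Y(\hat D)$ lifts to $Y^P$. This gives compatible maps $C_n\to D_n$. Extend them to surjections
\[
Q_n=C_n[z_d:d\in\hat D]\to D_n,\qquad z_d\mapsto d,
\]
and define
\[
\hat Q=\varprojlim Q_n,\qquad D'=D\times_{\hat D}\hat Q.
\]
Lift a basis of $D_1$ to $\hat Q$. Its image in the flat $A_n$-module $D_n$ is a basis, so the maps $Q_n\to D_n$ have compatible linear sections. Thus $\hat Q\to\hat D$ and $D'\to D$ are split surjective. They have the same kernel, which is flat over $A_\p$ by Lemma~\ref{lemma:towers}. The same lemma gives $\hat D\otimes\kappa(\p)=D_1$, and hence $D'\otimes\kappa(\p)=\hat Q\otimes\kappa(\p)=Q_1$. This is a polynomial ring over $C_1$, so the last assertion follows from (1).

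By Lemma~\ref{lemma:limits}, the points of $Y(Q_n)$ define a point of $Y(\hat Q)$ which agrees with $y$ over $\hat D$. Applying that lemma to the cospan gives $y'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flattening}]
List the primes of $A$ as $(\p_\xi)_{\xi<\lambda}$, choosing at each stage a prime which is maximal among those not yet listed. Then $\p_\xi\not\subseteq\p_\zeta$ for $\xi<\zeta$. Starting from $(D^0,y^0)$, obtain $(D^{\xi+1},y^{\xi+1})$ by applying Lemma~\ref{lemma:step} at $\p_\xi$. Let $N_\xi$ be the kernel of $D^{\xi+1}\to D^\xi$. At a limit ordinal $\mu$ put $D^\mu=\varprojlim_{\xi<\mu}D^\xi$. The splittings give compatible isomorphisms of $A$-modules
\[
D^\mu\cong D^0\times\prod_{\xi<\mu}N_\xi.
\]
Since $A$ is Noetherian, products of flat modules are flat, and tensoring with a finitely generated module preserves products. So $D^\mu$ is flat, and Lemma~\ref{lemma:limits} provides $y^\mu$. Put $(D,y)=(D^\lambda,y^\lambda)$.

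For $\zeta>\xi$ we have $\p_\xi N_\zeta=N_\zeta$. Thus $A/\p_\xi\otimes\prod_{\zeta>\xi}N_\zeta=0$, and the fiber of $D$ at $\p_\xi$ is that of $D^{\xi+1}$. So $\Spec D$ is a flat cover of both $Y$ and $\Spec S$ on every fiber over $A$. By Lemma~\ref{lemma:fiberwise}, $D$ is faithfully flat over $S$.

It remains to show that $y$ is a formal cover. The functor $Y|_{P,n}$ has affine diagonal, so for any $\Spec C\to Y|_{P,n}$ the pullback of $\Spec D$ is an affine scheme $\Spec C'$. To prove that $C\to C'$ is faithfully flat we may localize $C$ at a prime. It is then an algebra over $A'=A_\p/P^nA_\p$ for some $\p$ over $P$. By (2) and base change, we may replace $\Spec C$ by the affine scheme $Y^P\otimes A'$. Now (1) shows that $C$ is flat over $S\otimes A'$ and that $C'$ is flat over $D\otimes A'$. So both are flat over $A'$. We have seen that $C\to C'$ is faithfully flat on all fibers over $A'$, and Lemma~\ref{lemma:fiberwise} completes the proof.
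\end{proof}

\section{Proofs of the main theorems}\label{section:proofs}

\subsection{Building the hypergroupoid}

Let $\cA$ be pointwise Tannakian, with closed fiber functor $w$ over the Noetherian ring $B$. We apply \S\ref{section:covers} with $A=B$ and $f=w$. This only controls flatness over one vertex, so the first degree needs an extra argument.

\begin{lemma}\label{lemma:twosided}
Let $\Spec D\to U\times_FU$ be a formal cover, and let $s,t\colon B\to D$ be the two structure maps. If $s$ is flat, then so is $t$.
\end{lemma}

\begin{proof}
Let $\p$ lie over $P$. Both $\Spec(D\otimes_tB_{\p,n})$ and $\Spec J_P\times_Fx_\p$ are flat covers of $U\times_Fx_\p$. The second is an affine scheme which is flat over $B_{\p,n}$. Passing to their fiber product, we find that $D\otimes_tB_{\p,n}$ is flat over $B_{\p,n}$.

Let $\mathfrak r$ be a prime of $D$, lying over a prime $Q$ of $\cA$. The ring $D_{\mathfrak r}/Q^nD_{\mathfrak r}$ is now known to be flat over $B/Q^nB$ via both $s$ and $t$. By Lemma~\ref{lemma:towers}, $D^*=\varprojlim D_{\mathfrak r}/Q^nD_{\mathfrak r}$ is flat over $B$ via both maps. Note that $D\to\kappa(\mathfrak r)$ factors through $D^*$.

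Fix $P$ and a resolution $G_\bullet\to B/PB$ by finite free modules. Then $D\otimes_sG_\bullet$ resolves $D/PD$. So there is a chain map $c\colon D\otimes_tG_\bullet\to D\otimes_sG_\bullet$ inducing the identity on $H_0=D/PD$. Over each $D^*$ both complexes are free resolutions, so $c$ becomes a homotopy equivalence. The cone of $c$ is thus a complex of finite free modules, zero in negative homological degrees, which is acyclic over every residue field of $D$. It is therefore acyclic, and so $\Tor_i^B(B/PB,D)=0$ for $i>0$, with $B$ acting through $t$.

Together with the first paragraph for $n=1$, this gives $\Tor_i^B(\kappa(\p),D)=0$ for all $i>0$ and all $\p$. Now apply Lemma~\ref{lemma:fiberwise}.
\end{proof}

\begin{prop}\label{prop:hypergroupoid}
There is a flat hypergroupoid $U_\bullet$ with an augmentation to $F$ such that $U_0\to F$ is $w$ and $U_m\to Y_m$ is a formal cover for all $m\geq1$.
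\end{prop}

\begin{proof}
Suppose that $U_\bullet$ has been constructed with these properties in degrees less than $m$. We regard $\Gamma^j=\cO(U_j)$ as a flat $B$-algebra via the vertex $0$. The codegeneracies $\sigma^i$ are then $B$-linear.

We first deal with the degenerate simplices. For $j\leq m$ and $-1\leq k<j$, put
\[
M^j_k=\{(a_0,\dots,a_k)\in(\Gamma^{j-1})^{k+1}:\sigma^ia_l=\sigma^{l-1}a_i\text{ for }i<l\},
\]
with $M^j_{-1}=0$. For $j<m$ the map $(\sigma^0,\dots,\sigma^k)\colon\Gamma^j\to M^j_k$ is surjective. Indeed, if $a$ is a preimage of $(a_0,\dots,a_{k-1})$, then $a+d^{k+1}(a_k-\sigma^ka)$ is a preimage of $(a_0,\dots,a_k)$. We obtain exact sequences
\[
0\to M^j_k\to M^j_{k-1}\oplus\Gamma^{j-1}\to M^{j-1}_{k-1}\to0,
\]
so all $M^j_k$ are flat over $B$ by induction. The latching object in degree $m$ is the spectrum of the flat algebra $D^0=M^m_{m-1}$.

The canonical morphism $\Spec D^0\to U^{\partial\Delta^m}$ lifts to $Y_m$. For $m=1$ we use the identity of $w$. For $m=2$, degenerate triangles commute in $F$, and this can be checked over the pure extension $D^0\subseteq\Gamma^1\times\Gamma^1$ of $B$-modules. For $m\geq3$ there is nothing to check.

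The affine scheme $U^{\Lambda^m_0}$ is flat over $B$, and $Y_m$ is admissible over it. For $m=1$ it has type a). For $m\geq2$ it has type b), by \eqref{eq:horn} and the inductive hypothesis. Here $\gamma$ is the composite around the triangle if $m=2$, and the identity otherwise. Proposition~\ref{prop:flattening} gives a factorization
\[
\Spec D^0\to U_m\to Y_m
\]
in which $U_m$ is affine and flat over $B$ and the second morphism is a formal cover. This extends the augmented simplicial scheme to degree $m$.

For $m=1$ the two horn maps are flat by Lemma~\ref{lemma:twosided}, and they are surjective because they have a section. For $m\geq2$ and any $k$, the composite $U_m\to Y_m\to U^{\Lambda^m_k}$ is a formal cover by \eqref{eq:horn}. Its source and target are flat over $B$, so it is faithfully flat by Lemma~\ref{lemma:fiberwise}.
\end{proof}

\subsection{Proof of the recognition theorem}

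\begin{proof}[Proof of Theorem~\ref{thm:recognition}]
One implication is Proposition~\ref{prop:necessity}. For the other, let $X$ be the Noetherian stack presented by the hypergroupoid of Proposition~\ref{prop:hypergroupoid}. The augmentation $X\to F$ corresponds to a tensor functor $\Phi\colon\cA\to\Coh(X)$ with $p^*\Phi=w$.

Over $F_{P,n}$ all the matching maps $U_m\to Y_m$ are epimorphisms; for $m=0$ this follows from Lemma~\ref{lemma:jouanolou}. Hence $X|_{P,n}\simeq F_{P,n}$. Every field-valued point of $X$ lies over some $F_{P,1}$, which has affine diagonal. So $X$ has affine stabilizers.

Moreover, $x_\q\times_Xx_\p$ can be computed over $F_{P,n}$. By Proposition~\ref{prop:local}, the map \eqref{eq:basechange} is then the base change map for the affine morphism $x_\p\to F_{P,n}$, so it is bijective. By Lemma~\ref{lemma:comparison}, $\Phi$ is an equivalence.
\end{proof}

\subsection{Proof of the embedding theorem}

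\begin{lemma}\label{lemma:contractible}
Let $X$ be a Noetherian stack with affine stabilizers, and put $F=\Fib(\Coh(X))$. Let $A$ be Noetherian, $f\in F(A)$, and $G=X\times_F\Spec A$. Then $G(S)$ is contractible for every flat $A$-algebra $S$.
\end{lemma}

\begin{proof}
Choose a presentation $U_\bullet$ of $X$ with $U_0$ Noetherian. By Proposition~\ref{prop:necessity} and Lemma~\ref{lemma:matching}, $U_m\to Y_m$ is a formal cover for all $m\geq1$. The stack $G$ is associated to the simplicial presheaf $K_\bullet=U_\bullet\times_F\Spec A$ over $A$.

Given an $S$-point of $K^{\partial\Delta^m}$, let $Y$ be the functor of its extensions to $\Delta^m$. For $m=0$ it is admissible of type a). For $m\geq1$ it is a base change of $U_m\to Y_m$, hence a formal cover of $\Spec S$. It is affine if $m\geq2$. If $m=1$, it is the locus in $\Spec S\times_{U\times U}U_1$ where two isomorphisms agree, and the functors involved are isomorphic to $f$. So $Y$ is admissible in all cases. Proposition~\ref{prop:flattening} with $D^0=0$ shows that $Y$ has a point over a faithfully flat $S$-algebra.

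It follows that for flat $S$, every map $\partial\Delta^m\to G(S)$ extends to $\Delta^m$ after a faithfully flat extension. We can therefore build, degree by degree, a semisimplicial hypercover $V_\bullet$ of $\Spec S$ with faithfully flat matching maps, together with a point of $\lim G(V_\bullet)$. This is possible because all terms and matching objects of $V_\bullet$ are flat over $A$. The limit is $G(S)$, since hypersheaves satisfy descent for such hypercovers \cite[\S A.5.7]{SAG}. So $G(S)$ is nonempty. The same argument applies to all iterated path stacks of $G$, so $G(S)$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Let $U'_\bullet$ present $X'$, with $U'_0=\Spec A$ Noetherian. The map in question is
\[
\lim X(U'_\bullet)\to\lim F(U'_\bullet).
\]
A point of the target restricts to some $f\in F(A)$, and its restriction to $U'_m$ is a flat base change of $f$. By Lemma~\ref{lemma:contractible}, the fiber over this point is a limit of contractible spaces. This proves the first statement, and the second follows from Theorem~\ref{thm:recognition}.
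\end{proof}

\section{Examples}\label{section:examples}

\subsection{The hypotheses are needed}

\begin{example}
Condition ii) does not follow from i). Let $k$ be a field of characteristic different from $2$, and put $B=k[\epsilon]/(\epsilon^2)$. Let $\cA$ be the category of finitely generated $\mathbb Z/2$-graded $B$-modules whose odd part is killed by $\epsilon$, with the unsigned symmetry. The forgetful functor is a closed fiber functor.

Suppose that $\cA\simeq\Coh(X)$ for a Noetherian stack $X$, with arbitrary stabilizers. The odd copy of $k$ defines a $\mu_2$-torsor on the closed substack $\epsilon=0$. This torsor is \'etale, so it lifts to $X$. The lift is an invertible object with odd reduction, and $\cA$ has no such object.
\end{example}

\begin{example}
It is not enough for the category alone to be closed. Let $\cA$ be the category of maps $V_0\to V_1$ of finite dimensional $k$-vector spaces, with the pointwise tensor product. It is closed, and the forgetful functor to $\Mod_{k\times k}$ is a faithful exact tensor functor satisfying ii). The ideal $0\to k$ is idempotent but is not a direct summand of $\one$. This cannot happen on a Noetherian stack.
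\end{example}

\begin{example}
Higher stacks cannot be avoided. Let $B$ be a discrete valuation ring with uniformizer $\pi$ and fraction field $K$, and put
\[
H=\Spec\{g\in K[z^{\pm1}]:g(1)\in B\}.
\]
This flat group scheme is the automatic blowup of the identity of $\mathbb G_m$ (see \cite{DHS}). Its special fiber is trivial, and $H\to\mathbb G_m$ is an isomorphism over $K$.

Place the complex $H\to\mathbb G_m$ in degrees $2$ and $1$. The Dold--Kan correspondence gives a flat hypergroupoid, whose stack $X$ has stabilizer $\mathbb G_m$ at the closed point and trivial stabilizer at the generic point. Its coherent sheaves are the representations of $\mathbb G_m$ on which $H$ acts trivially. These are the finitely generated graded $B$-modules which are torsion in all nonzero degrees.

The sheaf $\pi_2X$ is the kernel of $H\to\mathbb G_m$. It is nontrivial, because $(z-1)/\pi$ is not a multiple of $z-1$ in $\cO(H)$. By Theorem~\ref{thm:embedding}, this pointwise Tannakian category does not come from any Noetherian 1-stack with affine stabilizers.
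\end{example}

\subsection{An analytic example}

\begin{example}
Let $T$ be a connected compact complex manifold whose proper closed analytic subsets are finite, and let $\cA$ be its category of coherent analytic sheaves. Cover $T$ by finitely many closed coordinate polydiscs $K_i$. The ring $B=\prod\cO(K_i)$ is Noetherian \cite{Fri}. By Cartan's Theorems A and B, $M\mapsto\prod M(K_i)$ is a closed fiber functor.

The primes of $\cA$ are $0$ and the ideals of points. Every object of $\cA_{0,n}$ is dualizable, and at a point $\cA_{P,n}$ is the category of finite modules over an Artinian ring. By Proposition~\ref{prop:local}, $\cA$ is pointwise Tannakian. It is therefore the category of coherent sheaves on a unique Noetherian stack with affine stabilizers. This applies to a very general complex torus of dimension at least three. There the resolution property fails by a theorem of Voisin \cite{Voi}, so $\cA$ is not weakly Tannakian.
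\end{example}

\end{document}
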